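\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}

\title{A Constant Spectral Gap for Every Connected\\ Random Quantum Circuit Architecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
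A standard way to imitate a Haar-random unitary on $n$ qubits is to apply independent random two-qubit gates at a prescribed sequence of locations, called the \emph{architecture}. How much can a bad architecture slow down convergence? Belkin et al.\ [PRX Quantum '24] conjectured that no architecture whose gates connect all the qubits has a smaller spectral gap than the one-dimensional brickwork. The known bounds deteriorate with the number of qubits or with the depth needed to connect them. We prove the conjecture for qubits up to an absolute constant factor: every connected architecture has spectral gap at least $c>0$, independently of the number of qubits, the number and order of the gates, and the moment $t$. Hence any circuit made of $O(nt+\log(1/\varepsilon))$ connected blocks is an $\varepsilon$-approximate $t$-design. We also show that when gate locations are sampled from a weighted graph, the gap equals the weight of the minimum cut up to an absolute constant, for all $t\geq2$. The proof localizes to light cones the charging argument that Gaitonde and Mossel used for systematic scan Gibbs samplers, and takes the brickwork gap of Baer and Haah as input.
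\end{abstract}

\section{Introduction}

Random unitaries are used throughout quantum information, in benchmarking, in sampling experiments, and as models of chaotic dynamics. A Haar-random unitary on $n$ qubits needs exponentially many gates, so one usually settles for an \emph{approximate $t$-design}: a distribution whose first $t$ moments are close to those of the Haar measure. The simplest candidate is a \emph{random quantum circuit}. One fixes a sequence $g_1,\ldots,g_L$ of pairs of qubits, the \emph{architecture}, and applies an independent Haar-random gate to each pair in turn. This is a random walk on the unitary group, and its spectral gap controls how fast the moments converge.

The best understood architecture is the one-dimensional \emph{brickwork}, which applies gates to $\{1,2\},\{3,4\},\ldots$ and then to $\{2,3\},\{4,5\},\ldots$. After a long line of work \cite{BHH,Haf,CHH}, Baer and Haah \cite{BH} recently showed that its gap is bounded below by an absolute constant. Many circuits of interest look quite different. A modular device may apply a very large number of gates inside its modules for each gate between them, and tree-like circuits have no translation symmetry at all. One cannot analyze such a circuit by deleting gates until a familiar one remains, because extra gates can \emph{decrease} the gap \cite{BAC1}.

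There is one obvious obstruction: if the gates do not form a connected graph on the qubits, the gap is zero for $t\geq 2$. Belkin, Allen, Ghosh, Kang, Lin, Sud, Chong, Fefferman, and Clark \cite[Conjecture 1]{Belkin} conjectured that there is no other, in the strong sense that every connected architecture has at least the gap of the brickwork. The consequence they draw is a \emph{universal connection count}: a bound on the number of connected blocks needed to form a design that does not depend on the architecture in any way.

We prove that such a universal bound holds. More precisely:
\begin{enumerate}
\item Every connected architecture on qubits has spectral gap at least an absolute constant, for all moments at once. This gives the conjectured gap and the conjectured connection count, each up to an absolute constant factor.
\item If gate locations are drawn independently from any distribution on pairs, then for every $t\geq 2$ the gap of one step is, up to an absolute constant, the smallest probability with which a gate crosses a cut.
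\end{enumerate}

\subsection{Background and Our Results}

Let $V=[n]$. For $A\subseteq V$ with $|A|\geq2$, let $\sP_A$ be the average of $U^{\otimes t}\otimes\overline U^{\otimes t}$ over a Haar-random unitary $U$ acting on the qubits in $A$. This is an orthogonal projection. The $t$-th \emph{moment operator} of an architecture is the product $\sQ=\sP_{g_L}\cdots\sP_{g_1}$, and its \emph{spectral gap} is $1-\|\sQ-\sP_V\|$. The architecture is \emph{connected} if the graph on $V$ with edges $g_1,\ldots,g_L$ is connected. Edges may repeat, and $L$ is not bounded in terms of $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for all $n\geq2$, all $t\geq1$, and every connected architecture $g_1,\ldots,g_L$ on $n$ qubits,
\[
\|\sP_{g_L}\cdots\sP_{g_1}-\sP_V\|\leq 1-c .
\]
\end{theorem}

For comparison, the bound of Belkin et al.\ \cite{Belkin} is exponentially small in the number of layers needed to connect the qubits. Even when combined with \cite{BH}, it gives a constant only if that number is bounded.

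Theorem \ref{thm:main} also holds for Haar-random gates on any number of qubits, and hence for qudits whose dimension is a power of two. It holds for non-Haar two-qubit gates with a constant that depends only on the gap of the individual gates. For qudits of any other dimension $q$ we get a constant that depends only on $q$ and $t$. These extensions are stated in Corollary \ref{cor:main}.

\begin{theorem}\label{thm:design}
Let $c$ be the constant of Theorem \ref{thm:main} and let $0<\varepsilon<1$. Suppose an architecture on $n$ qubits can be cut into $k$ consecutive blocks, each connected on $V$, where
\[
k\geq \frac1c\left(2nt\log 2+\log\frac1\varepsilon\right).
\]
Then the random circuit is an approximate $t$-design with multiplicative error $\varepsilon$.
\end{theorem}

The hypothesis can be checked directly from the list of gate locations. It therefore applies to each realization of any process that chooses locations independently of the gates.

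The most studied such process draws each location from a fixed distribution $p$ on pairs. One step then has moment operator $\sQ_p=\sum_g p(g)\sP_g$. Write
\[
\kappa(p)=\min_{\emptyset\neq S\subsetneq V}\ \sum_{g:\,|g\cap S|=1}p(g)
\]
for the weight of a minimum cut.

\begin{theorem}\label{thm:graph}
For all $n\geq 2$, all $t\geq2$, and every distribution $p$ on pairs of qubits,
\[
\frac c8\,\kappa(p)\leq 1-\|\sQ_p-\sP_V\|\leq\kappa(p).
\]
\end{theorem}

In particular, if $p$ is uniform on the edge set $E$ of a graph with edge connectivity $k\geq1$, the gap is $\Theta(k/|E|)$, and $O\big(\frac{|E|}{k}(nt+\log\frac1\varepsilon)\big)$ gates form a design.

We do not prove the exact form of the conjecture, that the brickwork is the precise minimizer of the gap. Our constant is effective but very small, and we make no attempt to optimize it.

\subsection{Overview of Techniques}

Our starting point is the argument by which Gaitonde and Mossel \cite{GM} compare systematic and random scan Gibbs samplers. Apply a sequence of orthogonal projections to a vector $f_0$, obtaining $f_1,\ldots,f_L$. By the Pythagorean theorem, the squared movements add up to the loss in squared norm:
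\[
\sum_{s=1}^L\|f_s-f_{s-1}\|^2=\|f_0\|^2-\|f_L\|^2.
\]
They show that any failure of the vector to be fixed by one of the projections can be charged to these movements. Their charge is spread over up to $L$ steps, so Cauchy--Schwarz costs a factor of order $L$. They also show that this loss is unavoidable for general projections, since a long product can rotate a vector slowly while losing almost no norm.

Random circuits have one additional property. Haar-random unitaries on overlapping sets \emph{glue}:
\begin{equation}\label{eq:glueintro}
\|\sP_A\sP_B-\sP_{A\cup B}\|\leq\rho^{|A\cap B|}
\end{equation}
for an absolute constant $\rho<1$. This follows quickly from the brickwork gap. We use it to make the charges decay geometrically, so that each movement receives only a bounded total charge.

\medskip\noindent\textbf{From Norm Loss to Walls.}
For disjoint $A$ and $B$, the projection $\sW(A,B)=\sP_A\sP_B-\sP_{A\cup B}$ detects a ``domain wall'' between $A$ and $B$. Read the circuit backwards and record the $n-1$ occasions on which a gate joins two components. Just after such a gate acts, there is no wall between its two ends. We follow this statement forwards in time, letting $A$ and $B$ be the light cones of the two ends. A gate that enlarges neither cone commutes with $\sW(A,B)$ and receives no charge, however many such gates there are. A gate that enlarges a cone to size $j$ receives a charge that is exponentially small in $j$, by \eqref{eq:glueintro}.

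\medskip\noindent\textbf{Counting Light Cones.}
The difficulty is that one gate may lie in exponentially many cones of size $j$, as happens in a binary tree. Since $\rho$ may be close to $1$, the charges need not be summable. We first regroup the circuit into subcircuits that each act on between $m$ and $2m^3$ sites, for a large constant $m$. An encoding argument then shows that a site lies in only $\exp(O(j\log m/m))$ of the relevant cones of size $j\geq m$. For large $m$ the decay wins.

\medskip\noindent\textbf{From Walls to the Gap.}
It remains to show that a vector with no walls between the final cones is close to the range of $\sP_V$. We decompose $\sI-\sP_V$ into orthogonal pieces, one for each of the $n-1$ joins. Each piece is controlled by the corresponding wall, up to an error that is exponentially small in the size of a cone. These errors are almost orthogonal to each other, so they add up without any factor depending on $n$.

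\medskip\noindent\textbf{Organization.}
Section \ref{sec:related} discusses earlier work. Section \ref{sec:prelim} states the results we quote and derives \eqref{eq:glueintro}. Section \ref{sec:proof} proves an abstract theorem on products of operators and deduces Theorems \ref{thm:main} and \ref{thm:design} and the lower bound of Theorem \ref{thm:graph}. Section \ref{sec:opt} gives the matching upper bound and shows that our hypotheses are needed.

\subsection{Related Work}\label{sec:related}

Brand\~ao, Harrow, and Horodecki \cite{BHH} proved that one-dimensional circuits have a gap of $1/\mathrm{poly}(t)$ per layer, and Haferkamp \cite{Haf} improved the exponent. Chen, Haah, Haferkamp, Liu, Metger, and Tan \cite{CHH} obtained a gap of $1/\mathrm{poly}(n)$ for all $t$, and of $1/\mathrm{polylog}(t)$ for $t$ up to $2^{\Omega(n)}$. Baer and Haah \cite{BH} proved a constant gap for the brickwork and a gap of $\Omega(1/n)$ per gate for the complete graph; see also Dong and Fan \cite{DF}. We use their brickwork theorem as a black box, and it is the reason our constant does not depend on $t$. Our contribution is that the constant does not depend on the architecture.

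The closest work is that of Belkin et al.\ \cite{Belkin}. They track the clusters formed as layers are added and lose a factor in the gap for each layer that merges clusters. For a block of $\ell$ layers in which every qubit is active, this gives a bound of the form $\gamma^{\ell-1}$, where $\gamma$ is a one-dimensional gap. With idle qubits they need either an extra factor $O(\log\log n)$ in the exponent or a one-dimensional estimate at local dimension $\sqrt q$. We borrow their cluster-merging viewpoint, and our Lemma \ref{lem:width} is a variant of their bound, which we apply only to subcircuits of constant width. Comparisons between Haar and non-Haar gates were given by Yada, Suzuki, Mitsuhashi, and Yoshioka \cite{YSMY}.

For locations sampled from a graph, Mittal and Hunter-Jones \cite{MH} showed that $O(|E|n\,\mathrm{poly}(t))$ gates suffice under restrictions on the degree and height of a spanning tree, and gave a quasi-polynomial bound in general. Writing before \cite{BH}, Belkin, Allen, and Clark \cite{BAC2} record $O(n^9\log n)$ gates as the best bound for $2$-designs on arbitrary graphs, and note that the conjectures of \cite{Belkin} would give $O(n^3\log n)$. Theorem \ref{thm:graph} gives $O(n^3)$.

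Certain structured circuits form designs at logarithmic or nearly logarithmic depth for fixed $t$ \cite{SHH,LaR}. For those circuits and small $t$, such bounds are stronger than Theorem \ref{thm:design}. They do not address the spectral gap of an arbitrary architecture.

Several of our tools come from the study of frustration-free Hamiltonians. The Pythagorean accounting of \cite{GM} is closely related to the proof of the detectability lemma \cite{AALV} given by Anshu, Arad, and Vidick \cite{AAV}. That lemma loses a factor depending on how many projections fail to commute with a given one, which is unbounded here. The passage from a gap to \eqref{eq:glueintro} is a known light-cone argument \cite{AAV,KL}. The decomposition in Section \ref{sec:static} is in the spirit of Nachtergaele's martingale method \cite{Nac}, and we sum its errors as in the Cotlar--Stein lemma.

\section{Preliminaries}\label{sec:prelim}

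All Hilbert spaces are finite-dimensional. We write $\|\cdot\|$ for both the norm of a vector and the operator norm, and $x_+=\max\{x,0\}$. Elements of $V=[n]$ are called \emph{sites}. Two sets \emph{meet} if they intersect.

\subsection{Random Circuits, Moment Operators and Designs}

Let each site carry the space $\mathbb C^q$, where $q\geq2$. For $|A|\geq2$ let
\[
\sP_A=\mathbb E\big[U^{\otimes t}\otimes\overline U^{\otimes t}\big],
\]
where $U$ is Haar-random on the sites of $A$ and acts as the identity elsewhere. This is the orthogonal projection onto the vectors fixed by all unitaries on $A$. By convention, $\sP_A=\sI$ if $|A|\leq1$. The brickwork on $n$ sites applies the gates $\{i,i+1\}$, $1\leq i<n$, first for odd $i$ and then for even $i$.

\begin{theorem}[\cite{BHH,BH}]\label{thm:brick}
For all $q\geq2$ and $t\geq1$ there is $\gamma(q,t)\in(0,1)$ such that the brickwork on any number of sites has spectral gap at least $\gamma(q,t)$. For $q=2$ one may take $\gamma(2,t)=2^{-53}$ for all $t$.
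\end{theorem}

The first statement is the one-dimensional gap bound of \cite{BHH} combined with the detectability lemma \cite{AALV,AAV}. The second is part of the main theorem of \cite{BH}.

A distribution on unitaries is an \emph{approximate $t$-design with multiplicative error $\varepsilon$} if its channel $\Phi(\cdot)=\mathbb E[U^{\otimes t}(\cdot)U^{*\otimes t}]$ satisfies $(1-\varepsilon)\Phi_{\mathrm{Haar}}\preceq\Phi\preceq(1+\varepsilon)\Phi_{\mathrm{Haar}}$ in the completely positive order. The following three facts are not needed for Theorem \ref{thm:main}.

\begin{lemma}[\cite{BHH}]\label{lem:design}
A distribution with $t$-th moment operator $\sQ$ is an approximate $t$-design with multiplicative error $q^{2nt}\|\sQ-\sP_V\|$.
\end{lemma}

\begin{lemma}[Quantum union bound \cite{Gao}]\label{lem:gao}
For orthogonal projections $\sP_1,\ldots,\sP_L$ and any vector $f$,
\[
\|f\|^2-\|\sP_L\cdots\sP_1f\|^2\leq4\sum_{s=1}^L\|(\sI-\sP_s)f\|^2 .
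\]
\end{lemma}

\begin{theorem}[\cite{NW,Tut}]\label{thm:trees}
Every $2k$-edge-connected multigraph has $k$ edge-disjoint spanning trees.
\end{theorem}

\subsection{Gluing Systems}

We isolate the properties of the projections that the proof uses.

\begin{definition}
Let $0<\rho<1$. A \textbf{$\rho$-gluing system} on $V$ is a family $(\sP_A)_{A\subseteq V}$ of orthogonal projections, with $\sP_A=\sI$ for $|A|\leq1$, such that:
\begin{itemize}
\item[(P1)] $\sP_A\sP_B=\sP_B\sP_A=\sP_B$ whenever $A\subseteq B$;
\item[(P2)] $\sP_A$ and $\sP_B$ commute whenever $A\cap B=\emptyset$;
\item[(P3)] $\|\sP_A\sP_B-\sP_{A\cup B}\|\leq\rho^{|A\cap B|}$ for all $A,B$.
\end{itemize}
For disjoint $A$ and $B$, the \textbf{wall} between them is $\sW(A,B)=\sP_A\sP_B-\sP_{A\cup B}$.
\end{definition}

By (P1) and (P2), a wall is an orthogonal projection and $\sW(A,B)\preceq\sI-\sP_{A\cup B}$.

\begin{lemma}\label{lem:glue}
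The Haar projections form a $\rho$-gluing system with $\rho=1-\gamma(q,t)$.
\end{lemma}

\begin{proof}
Property (P1) is invariance of the Haar measure, and (P2) is clear. Property (P3) is immediate if the sets are disjoint or nested. Otherwise let $k=|A\cap B|\geq1$, and number the sites of $A\cup B$ so that $A=\{1,\ldots,a\}$ and $B=\{b,\ldots,n'\}$ with $a=b+k-1$. For $1\leq j\leq k+1$, let $\sE_j$ be the product of the $\sP_{\{i,i+1\}}$ over $1\leq i<n'$ with $i\equiv b+j-1\pmod 2$. Each $\sE_j$ is a projection, and $\sE_{j+1}\sE_j$ is the brickwork operator on $A\cup B$ or its adjoint. Hence
\[
\|\sE_{k+1}\cdots\sE_1-\sP_{A\cup B}\|=\big\|(\sE_{k+1}\sE_k-\sP_{A\cup B})\cdots(\sE_2\sE_1-\sP_{A\cup B})\big\|\leq\rho^k .
\]
Call the gate $\{i,i+1\}$ of layer $j$ a \emph{$B$-gate} if $i\geq b+j-1$. Such a gate lies in $B$. Any other gate has $i\leq b+j-3\leq a-1$ by parity, so it lies in $A$. A gate that meets a $B$-gate of a later layer is itself a $B$-gate. We may therefore apply all $B$-gates first without changing the product. By (P1) they are absorbed by $\sP_B$ and the others by $\sP_A$, so
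\[
\sP_A\sP_B-\sP_{A\cup B}=\sP_A(\sE_{k+1}\cdots\sE_1-\sP_{A\cup B})\sP_B .\qedhere
\]
\end{proof}

The next two inequalities hold in any $\rho$-gluing system and for any vector $\varphi$.

\begin{lemma}\label{lem:union}
If $A$ meets $B$, then
\[
\big(1-\rho^{|A\cap B|}\big)\|(\sI-\sP_{A\cup B})\varphi\|\leq\|(\sI-\sP_A)\varphi\|+\|(\sI-\sP_B)\varphi\| .
\]
\end{lemma}

\begin{proof}
Apply (P3) to the identity
\[
\sI-\sP_{A\cup B}=(\sI-\sP_A)+\sP_A(\sI-\sP_B)+(\sP_A\sP_B-\sP_{A\cup B})(\sI-\sP_{A\cup B}).\qedhere
\]
\end{proof}

The second inequality says that enlarging one side of a wall costs very little. It is important that the error term involves only the side being enlarged.

\begin{lemma}\label{lem:wall}
Let $\emptyset\neq A\subseteq A'$, let $B$ be disjoint from $A'$, and let $\theta=\rho^{|A|}$. Then
\[
(1-\theta^2)\|\sW(A',B)\varphi\|\leq\|\sW(A,B)\varphi\|+\theta\,\|(\sI-\sP_{A'})\varphi\| .
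\]
\end{lemma}

\begin{proof}
Write $\sW'=\sW(A',B)$ and $\sG=\sW'\sP_{A\cup B}=\sP_{A'}\sP_{A\cup B}-\sP_{A'\cup B}$. By (P3), $\|\sG\|\leq\theta$. Since $\sW'=\sW'\sP_A\sP_B$, we have
\[
\sW'=\sW'\,\sW(A,B)+\sG(\sI-\sP_{A'})+\sG\sP_{A'} .
\]
By (P1), $\sG\sP_{A'}=\sP_{A'}\sP_{A\cup B}\sP_{A'}-\sP_{A'\cup B}=\sG\sG^*$. Also $\sG^*=\sG^*\sW'$. Thus $\|\sG\sP_{A'}\varphi\|\leq\theta^2\|\sW'\varphi\|$, and the triangle inequality finishes the proof.
\end{proof}

\section{Spectral Gaps of Connected Circuits}\label{sec:proof}

Fix a $\rho$-gluing system on $V$. We will treat whole subcircuits as single gates, so we allow gates that are not projections.

\begin{definition}
Let $0<\eta\leq1$. A \textbf{circuit with local gap $\eta$} is a sequence of operators $\sT_1,\ldots,\sT_L$, called \textbf{gates}, with \textbf{supports} $g_1,\ldots,g_L\subseteq V$ of size at least two, such that:
\begin{itemize}
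\item[(C1)] $\sT_s\sP_{g_s}=\sP_{g_s}\sT_s=\sP_{g_s}$ and $\|\sT_s-\sP_{g_s}\|\leq1-\eta$;
\item[(C2)] $\sT_s$ commutes with $\sP_A$ if $A\cap g_s=\emptyset$, and with $\sT_r$ if $g_r\cap g_s=\emptyset$.
\end{itemize}
The circuit is \textbf{connected on $S$} if its supports have union $S$ and form a connected hypergraph.
\end{definition}

We often identify a gate with its time $s$ or with its support. By (C1), $\sT_s$ is the identity on the range of $\sP_{g_s}$, and it maps the orthogonal complement to itself with norm at most $1-\eta$. So $\sT_s$ is a contraction, and the Pythagorean theorem gives
\begin{equation}\label{eq:pyth}
\eta\,\|(\sI-\sP_{g_s})\varphi\|^2\leq\|\varphi\|^2-\|\sT_s\varphi\|^2 .
\end{equation}
Moreover $\sT_s\sP_A=\sP_A\sT_s=\sP_A$ if $g_s\subseteq A$. Thus $\sT_s$ commutes with $\sP_A$ whenever $g_s$ is contained in $A$ or disjoint from it.

All of our lower bounds on gaps come from the following statement.

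\begin{theorem}\label{thm:abstract}
For all $0<\rho<1$ and $0<\eta\leq1$ there is $c(\rho,\eta)>0$ with the following property. In any $\rho$-gluing system on $V$, every circuit of two-site gates that has local gap $\eta$ and is connected on $V$ satisfies
\[
\|\sT_L\cdots\sT_1-\sP_V\|\leq1-c(\rho,\eta).
\]
\end{theorem}

We give the applications first.

\begin{corollary}[Theorem \ref{thm:main}, general form]\label{cor:main}
Consider independent random gates on qudits of dimension $q$, whose supports form a connected hypergraph on $V$. Let $\rho=1-\gamma(q,t)$.
\begin{enumerate}
\item If each gate acts on two sites, and its $t$-th moment operator is within $1-\eta$ of the Haar projection on those sites, then the circuit has spectral gap at least $c(\rho,\eta)$.
\item If each gate is Haar-random on its support, of any size at least two, then the circuit has spectral gap at least $c(\rho,1)$.
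\end{enumerate}
In particular, Theorem \ref{thm:main} holds with $c=c(1-2^{-53},1)$.
\end{corollary}

\begin{proof}
The moment operators of the gates satisfy (C1) by the hypothesis and Haar invariance, and (C2) because disjoint sets of sites correspond to different tensor factors. The first claim follows from Lemma \ref{lem:glue} and Theorem \ref{thm:abstract}. For the second, replace each gate by $k$ repetitions of a brickwork on its support and apply the first claim with $\eta=1$. As $k\to\infty$, the moment operator converges to the original one by Theorem \ref{thm:brick}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:design}]
Let $\sQ_1,\ldots,\sQ_k$ be the moment operators of the blocks. By (P1), $\sQ_k\cdots\sQ_1-\sP_V=(\sQ_k-\sP_V)\cdots(\sQ_1-\sP_V)$, which has norm at most $e^{-ck}\leq 2^{-2nt}\varepsilon$. Now apply Lemma \ref{lem:design}.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:graph}]
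List the edges of a spanning tree $\mathcal T$ in any order. Theorem \ref{thm:main} and Lemma \ref{lem:gao} give
\[
\sum_{g\in\mathcal T}(\sI-\sP_g)\succeq\frac c4(\sI-\sP_V).
\]
By continuity we may assume $p$ is rational. Choose $D\geq1$ so that every $Dp(g)$ is an even integer. The multigraph with $Dp(g)$ copies of each pair $g$ has $D\kappa(p)/2$ edge-disjoint spanning trees by Theorem \ref{thm:trees}. Summing over these trees and dividing by $D$ gives $\sI-\sQ_p\succeq\frac c8\kappa(p)(\sI-\sP_V)$. Since $\sQ_p$ is positive semidefinite, this is the claim.
\end{proof}

The rest of this section proves Theorem \ref{thm:abstract}.

\subsection{From Small Gates to Large Gates}

We begin with a crude bound that depends on the number of sites but not on the number of gates.

\begin{lemma}\label{lem:width}
For each $k\geq2$ there is $\eta_k=\eta_k(\rho,\eta)>0$ such that every circuit with local gap $\eta$ that is connected on a set $S$ with $|S|\leq k$ satisfies $\|\sT_L\cdots\sT_1-\sP_S\|\leq1-\eta_k$.
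\end{lemma}

\begin{proof}
For a vector $f$, define $\delta\geq0$ by $\delta^2=\|f\|^2-\|\sT_L\cdots\sT_1f\|^2$. It suffices to show $\|(\sI-\sP_S)f\|\leq\alpha_k\delta$ for some finite $\alpha_k=\alpha_k(\rho,\eta)$. We use induction on $k$, starting from the vacuous case $k=1$ with $\alpha_1=0$.

Let $s$ be the first time at which $g_1,\ldots,g_s$ is connected on $S$. The gates before $s$ split into connected subcircuits on disjoint sets $Z_1,\ldots,Z_p$, where $0\leq p\leq k$. Each $Z_i$ is a proper subset of $S$ that meets $g_s$, and $S=g_s\cup Z_1\cup\cdots\cup Z_p$. Let $\sR_i$ be the ordered product of the gates of the $i$th subcircuit. The $\sR_i$ are commuting contractions with product $\sR=\sT_{s-1}\cdots\sT_1$, so $\|\sR_if\|\geq\|\sR f\|\geq\|\sT_L\cdots\sT_1f\|$. By induction,
\[
\|(\sI-\sP_{Z_i})f\|\leq\alpha_{k-1}\delta .
\]
Since $\sR_i$ fixes $\sP_{Z_i}f$, we get $\|f-\sR_if\|\leq2\alpha_{k-1}\delta$, and therefore $\|f-\sR f\|\leq2k\alpha_{k-1}\delta$. Applying \eqref{eq:pyth} to $\sR f$ now gives
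\[
\|(\sI-\sP_{g_s})f\|\leq\big(\eta^{-1/2}+2k\alpha_{k-1}\big)\delta .
\]
Finally, add $Z_1,\ldots,Z_p$ to $g_s$ one at a time using Lemma \ref{lem:union}.
\end{proof}

\begin{lemma}\label{lem:coarse}
Let $2\leq m\leq n$ and $M=2m^3$. For every circuit of two-site gates with local gap $\eta$ that is connected on $V$, there is a circuit with the same product that is connected on $V$, has local gap $\eta_M$, and has all supports of size between $m$ and $M$.
\end{lemma}

\begin{proof}
The \emph{predecessor} of a gate is the latest earlier gate that meets it, if there is one. Its \emph{successor} is defined symmetrically. By (C2), we may move a gate back until it directly follows its predecessor, and then \emph{fuse} the two into one gate at the position of the predecessor. The operators are multiplied and the supports are united. We may likewise fuse a gate into its successor. These moves preserve the product and connectivity, and every resulting gate is the product of a connected circuit of original gates. By Lemma \ref{lem:width}, it suffices to reach supports of the stated sizes. Call a gate \emph{small} if it has fewer than $m$ sites, and \emph{large} otherwise.

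First, as long as some small gate has a small predecessor, fuse them. When this stops, all gates have at most $2m$ sites, and each small gate has either a large predecessor or none.

Second, record these predecessors, and fuse each small gate that has one into it, treating the small gates in chronological order. This is legal. When we treat a gate $s$ with recorded predecessor $r$, everything currently between $r$ and $s$ is made of gates that were between them at the start of this stage, so none of it meets $g_s$. Small gates with the same predecessor $r$ are pairwise disjoint and all meet $g_r$, so there are at most $|g_r|$ of them. Each large gate therefore grows by a factor of at most $m$.

The remaining small gates had no predecessor, so they are pairwise disjoint. They still have no predecessor, because any small gate that met one of them was fused into a large gate lying after it. Since the circuit is connected on $n\geq m$ sites, each of them has a successor, which must be large. Third, fuse them into their successors by the mirror image of the second stage. All gates are now large and have at most $2m^3$ sites.
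\end{proof}

We now fix the parameters. Let $\beta=\rho^{-1/4}>1$ and $M=2m^3$, and for $j\geq1$ put
\[
N(j)=2jM^2\big(3m^2M^2\big)^{j/m},\qquad \epsilon_j=\left(\frac{18j^2(\beta\rho)^j}{1-\rho}\right)^{1/2}.
\]
Choose $m=m(\rho)\geq 2$ so large that
\begin{gather}
N(j)\leq\beta^j\quad\text{for all }j\geq m,\label{eq:m1}\\
(1-\rho^i)^{-1}\leq\beta^k\quad\text{for all }i,k\geq1\text{ with }i+k\geq m,\label{eq:m2}\\
\sum_{j\geq m}\epsilon_j\leq\frac14 .\label{eq:m3}
\end{gather}
Condition \eqref{eq:m1} holds for large $m$ because $j^{-1}\log N(j)=O(\log m/m)$ uniformly in $j\geq m$. For \eqref{eq:m2}, either $i\geq m/2$ and the left side is close to $1$, or $k\geq m/2$ and the right side is large. Condition \eqref{eq:m3} holds for large $m$ because $\beta\rho<1$. Since $N$ is increasing, \eqref{eq:m1} also gives $N(j)\leq\beta^{m+j}$ for every $j\geq1$.

\emph{From now until the proof of Theorem \ref{thm:abstract}, the circuit is connected on $V$ and $m\leq|g_s|\leq M$ for all $s$.}

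\subsection{Counting Light Cones}

For $A\subseteq V$ and $r\leq s$, define the \emph{light cone} $\Gamma_{r,s}(A)$ by $\Gamma_{r,r}(A)=A$ and
\[
\Gamma_{r,s}(A)=\begin{cases}\Gamma_{r,s-1}(A)\cup g_s&\text{if $g_s$ meets $\Gamma_{r,s-1}(A)$},\\ \Gamma_{r,s-1}(A)&\text{otherwise.}\end{cases}
\]
The cone of a set is the union of the cones of its sites, and it can only grow when $r$ is decreased.

We select the cones to follow by reading the circuit backwards. Start with the partition $\mathcal P_0$ of $V$ into single sites. For $s=L,L-1,\ldots,1$, as long as $g_s$ meets two different parts, choose two such parts and replace them by their union. By connectivity there are exactly $n-1$ such \emph{merges}. Number them $e=1,\ldots,n-1$ in the order they are made, and let $\mathcal P_e$ be the partition after merge $e$. The two parts $X_e,Y_e\in\mathcal P_{e-1}$ that are united are the \emph{sides} of $e$. The sides that contain a given site are strictly nested, so they have distinct sizes.

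For a side $X$, let $\tau=\tau(X)$ be the time of the gate that caused its merge, and define
\[
\Gamma_X(s)=\Gamma_{\tau,s}(X\cap g_\tau)\qquad\text{for }\tau\leq s\leq L .
\]

\begin{lemma}\label{lem:sides}
Let $X$ be a side. Every gate later than $\tau(X)$ is contained in $X$ or disjoint from it, and so $\Gamma_X(s)\subseteq X$. Moreover, either $\Gamma_X(L)=X$ or $|\Gamma_X(L)|\geq m$.
\end{lemma}

\begin{proof}
Just before gate $\tau=\tau(X)$ is read, the parts are the connected components of the hypergraph on $V$ formed by the later gates. The side $X$ is a union of such components, each of which meets $g_\tau$. This gives the first claim. If some later gate meets $X\cap g_\tau$, then $\Gamma_X(L)$ contains that gate and has at least $m$ sites. Otherwise each of these components is a single site of $g_\tau$, so $X\subseteq g_\tau$ and $\Gamma_X(L)=X$.
\end{proof}

\begin{lemma}\label{lem:count}
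Fix a site $x$, a time $s$, and $j\geq1$. At most $N(j)$ sides $X$ satisfy $\tau(X)\leq s$, $x\in\Gamma_X(s)$, and $|\Gamma_X(s)|\leq j$.
\end{lemma}

\begin{proof}
In this proof we consider only gates up to time $s$. A \emph{path} is an increasing sequence of gates in which consecutive gates meet. Say that $r$ \emph{leads to} $r'$ if there is a path from $r$ to $r'$, allowing $r'=r$. Then $U_r:=\Gamma_{r,s}(g_r)$ is the union of the gates that $r$ leads to. Call $r$ \emph{useful} if $x\in U_r$. For each site $y$ that lies in a useful gate, let $\ell(y)$ be the last useful gate containing $y$. Call the gates $\ell(y)$ \emph{critical}.

We first claim that the number of critical gates $r$ with $|U_r|\leq j$ is at most
\begin{equation}\label{eq:critical}
H=\big(3m^2M^2\big)^{j/m}.
\end{equation}
We may assume that a useful gate exists. Then $x$ lies in some gate, so $\ell(x)$ is defined.

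Every critical gate $r\neq\ell(x)$ meets a later critical gate. Indeed, if $x\in g_r$, then $\ell(x)$ is such a gate. Otherwise, the second gate on a path from $r$ to a gate containing $x$ is useful and shares a site $y$ with $g_r$, and $\ell(y)$ is such a gate. So from each critical gate there is a path of critical gates to $\ell(x)$.

Let $d(r)$ be the number of critical gates that $r$ leads to. Each of them equals $\ell(y)$ for some $y\in U_r$, so $d(r)\leq|U_r|$. If two critical gates $r<r'$ meet, then $d(r)>d(r')$. In particular, a critical gate is determined by any one of its sites together with its value of $d$.

Now let $r$ be critical with $|U_r|\leq j$, and take a shortest path $r=r_p<\cdots<r_1<r_0=\ell(x)$ of critical gates. Gates that are not consecutive on it are disjoint, since otherwise it could be shortened. Thus $g_{r_0},g_{r_2},g_{r_4},\ldots$ are disjoint subsets of $U_r$ with at least $m$ sites each, and so $p\leq2j/m$. The path is determined by the values $1\leq d(r_1)<\cdots<d(r_p)\leq j$ and, for each $i\geq1$, one site of $g_{r_{i-1}}\cap g_{r_i}$. Given $r_{i-1}$, there are at most $M$ choices for that site. The number of possibilities for $r$ is therefore at most
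\[
\sum_{p\leq2j/m}\binom jpM^p\leq(mM)^{2j/m}\sum_{p=0}^j\binom jpm^{-p}=(mM)^{2j/m}\Big(1+\frac1m\Big)^j\leq H ,
\]
which proves the claim.

Let $X$ be a side as in the statement, with $\tau=\tau(X)$. Choose a site $a\in X\cap g_\tau$ with $x\in\Gamma_{\tau,s}(\{a\})$. If $a\neq x$, there is a first gate $r$ in $(\tau,s]$ containing $a$, and $U_r=\Gamma_{\tau,s}(\{a\})\subseteq\Gamma_X(s)$. So $r$ is useful and leads to $\ell(a)$, which gives $|U_{\ell(a)}|\leq j$. By \eqref{eq:critical}, there are at most $1+MH\leq2MH$ possibilities for $a$.

It remains to bound the number of sides that choose the same $a$. Suppose $X$ and $X'$ do, with times $\tau<\tau'$. Then $\Gamma_{\tau,s}(\{a\})$ contains both $\Gamma_{\tau',s}(\{a\})$ and $g_{\tau'}$. The first of these lies in $X'$ by Lemma \ref{lem:sides}, while the second does not. So the cones of $a$ at distinct such times have distinct sizes, and at most $j$ times occur. A gate causes fewer than $M$ merges, and $a$ lies in at most one side of each. The total number of sides is at most $2MH\cdot jM=N(j)$.
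\end{proof}

\subsection{From Norm Loss to Walls}

For each merge $e$, write $A_e=\Gamma_{X_e}(L)$ and $B_e=\Gamma_{Y_e}(L)$ for the final cones of its sides. They are disjoint by Lemma \ref{lem:sides}. We name the sides so that $|A_e|\leq|B_e|$. The next proposition is the charging argument.

\begin{proposition}\label{prop:charge}
There is $C_*=C_*(\rho)$ such that the following holds. For any vector $f_0$, let $f_s=\sT_sf_{s-1}$ and $\lambda_s=\|(\sI-\sP_{g_s})f_{s-1}\|$. Then
\[
\sum_{e=1}^{n-1}\|\sW(A_e,B_e)f_L\|^2\leq C_*\sum_{s=1}^L\lambda_s^2 .
\]
\end{proposition}

\begin{proof}
Below, $C$ denotes a constant that depends only on $\rho$ and may change from line to line. Recall that $m$, $M$ and $\beta$ depend only on $\rho$. By (C1), $\|(\sI-\sP_{g_s})f_s\|\leq\lambda_s$.

For a side $X$, put $n_X(s)=|\Gamma_X(s)|$. Let $J_X$ consist of $\tau(X)$ and all later times at which $\Gamma_X$ grows. Then $n_X$ is strictly increasing on $J_X$, and $g_s$ meets $\Gamma_X(s)$ for every $s\in J_X$.

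\emph{Step 1: one cone.} We claim that for $s\in J_X$ and $\varphi\in\{f_{s-1},f_s\}$,
\begin{equation}\label{eq:cone}
\|(\sI-\sP_{\Gamma_X(s)})\varphi\|\leq\beta^{n_X(s)}\sum_{r\in J_X,\ r\leq s}\lambda_r .
\end{equation}
For $s=\tau(X)$ this holds because $\Gamma_X(s)\subseteq g_s$. Now let $s'<s$ be consecutive elements of $J_X$, and put $A=\Gamma_X(s')$. Each gate strictly between $s'$ and $s$ is contained in $A$ or disjoint from it, so it commutes with $\sP_A$. Hence $\|(\sI-\sP_A)f_{s-1}\|\leq\|(\sI-\sP_A)f_{s'}\|$. The numbers $|g_s\cap A|$ and $|g_s\setminus A|=n_X(s)-n_X(s')$ are positive and add up to at least $m$. By Lemma \ref{lem:union} and \eqref{eq:m2},
\[
\|(\sI-\sP_{\Gamma_X(s)})f_{s-1}\|\leq\beta^{n_X(s)-n_X(s')}\big(\|(\sI-\sP_A)f_{s'}\|+\lambda_s\big).
\]
By induction this gives \eqref{eq:cone} for $f_{s-1}$. It follows for $f_s$ because $\sT_s$ commutes with $\sP_{\Gamma_X(s)}$.

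\emph{Step 2: one wall.} Fix a merge with sides $X,Y$ and time $\tau$, and put
\[
w(s)=\|\sW(\Gamma_X(s),\Gamma_Y(s))f_s\|\qquad\text{for }\tau\leq s\leq L .
\]
Both cones start inside $g_\tau$, so $w(\tau)\leq\lambda_\tau$. Let $s>\tau$. By Lemma \ref{lem:sides}, $g_s$ meets at most one of $X$ and $Y$, so at most one cone grows at time $s$. Also, $g_s$ is either disjoint from both $\Gamma_X(s)$ and $\Gamma_Y(s)$ or contained in one of them. So $\sT_s$ commutes with the wall between them, and
\[
w(s)\leq\|\sW(\Gamma_X(s),\Gamma_Y(s))f_{s-1}\| .
\]
If neither cone grows, this says $w(s)\leq w(s-1)$. If the cone of $Z\in\{X,Y\}$ grows, Lemma \ref{lem:wall} gives
\[
w(s)\leq\frac{w(s-1)+\theta\,\|(\sI-\sP_{\Gamma_Z(s)})f_{s-1}\|}{1-\theta^2},\qquad\theta=\rho^{n_Z(s-1)}\leq\rho^{n_Z(s)-M}.
\]
Each value of $\theta$ occurs at most once per side. The product of all the factors $(1-\theta^2)^{-1}$ is therefore at most $\prod_{k\geq1}(1-\rho^{2k})^{-2}<\infty$. Iterating and using \eqref{eq:cone},
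\begin{align*}
w(L)&\leq C\lambda_\tau+C\sum_{Z\in\{X,Y\}}\sum_{s\in J_Z}(\beta\rho)^{n_Z(s)}\sum_{r\in J_Z,\ r\leq s}\lambda_r\\
&\leq C\sum_{Z\in\{X,Y\}}\sum_{r\in J_Z}(\beta\rho)^{n_Z(r)}\lambda_r .
\end{align*}
In the second line we summed a geometric series in $n_Z(s)$, and absorbed $C\lambda_\tau$ using $n_Z(\tau)\leq M$. The weights $(\beta\rho)^{n_Z(r)}$ add up to at most $2/(1-\beta\rho)$, so Cauchy--Schwarz costs only a constant:
\begin{equation}\label{eq:onewall}
w(L)^2\leq C\sum_{Z\in\{X,Y\}}\sum_{r\in J_Z}(\beta\rho)^{n_Z(r)}\lambda_r^2 .
\end{equation}

\emph{Step 3: all walls.} Sum \eqref{eq:onewall} over all merges. If $r\in J_Z$, then $\Gamma_Z(r)$ contains one of the at most $M$ sites of $g_r$. By Lemma \ref{lem:count}, at most $MN(j)\leq M\beta^{m+j}$ sides $Z$ have $r\in J_Z$ and $n_Z(r)=j$. The total coefficient of $\lambda_r^2$ is thus at most $CM\beta^m\sum_{j\geq1}(\beta^2\rho)^j$. This is finite because $\beta^2\rho=\rho^{1/2}$.
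\end{proof}

\subsection{From Walls to the Gap}\label{sec:static}

We now show that the $n-1$ final walls detect every vector orthogonal to the range of $\sP_V$.

\begin{proposition}\label{prop:static}
If $\sP_V\varphi=0$, then $\displaystyle\|\varphi\|^2\leq4\sum_{e=1}^{n-1}\|\sW(A_e,B_e)\varphi\|^2$.
\end{proposition}

\begin{proof}
Let $\Pi_e$ be the product of the $\sP_Z$ over all parts $Z\in\mathcal P_e$. These projections decrease from $\Pi_0=\sI$ to $\Pi_{n-1}=\sP_V$. So the $\Delta_e=\Pi_{e-1}-\Pi_e$ are mutually orthogonal projections, and $\|\varphi\|^2=\sum_e\|\Delta_e\varphi\|^2$. Put $Z_e=X_e\cup Y_e$, and let $\sR_e$ be the product of the $\sP_Z$ over the other parts of $\mathcal P_e$. Then $\Delta_e=\sR_e(\sP_{X_e}\sP_{Y_e}-\sP_{Z_e})$. Note that $\Delta_e\sP_D=\Delta_e$ whenever $D$ lies in a part of $\mathcal P_{e-1}$.

\emph{Step 1: the error terms.} Since $\Delta_e=\Delta_e\sP_{A_e}\sP_{B_e}$, we have
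\begin{equation}\label{eq:split}
\Delta_e=\Delta_e\sW(A_e,B_e)+\sF_e+\sG_e ,
\end{equation}
where
\begin{align*}
\sF_e&=\Delta_e\sP_{A_e\cup Y_e}=\sR_e\big(\sP_{X_e}\sP_{A_e\cup Y_e}-\sP_{Z_e}\big),\\
\sG_e&=\Delta_e\big(\sP_{A_e\cup B_e}-\sP_{A_e\cup Y_e}\big)=\sR_e\sP_{X_e}\big(\sP_{Y_e}\sP_{A_e\cup B_e}-\sP_{A_e\cup Y_e}\big).
\end{align*}
Say that $\sF_e$ has \emph{order} $|A_e|$ and $\sG_e$ has \emph{order} $|B_e|$. By (P3), an operator of order $j$ has norm at most $\rho^j$. Also, $\sF_e=0$ if $A_e=X_e$, and $\sG_e=0$ if $B_e=Y_e$. By Lemma \ref{lem:sides}, every operator of order less than $m$ vanishes.

Fix $j\geq m$, and let $(\sK_e)_{e\in\mathcal E}$ be either the family of all $\sF_e$ of order $j$ or the family of all $\sG_e$ of order $j$. We will show that
\begin{equation}\label{eq:bessel}
\sum_{e\in\mathcal E}\|\sK_e\varphi\|^2\leq\epsilon_j^2\|\varphi\|^2 .
\end{equation}
This suffices. Indeed, \eqref{eq:split}, \eqref{eq:bessel} and Minkowski's inequality give
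\[
\|\varphi\|\leq\Big(\sum_e\|\sW(A_e,B_e)\varphi\|^2\Big)^{1/2}+2\sum_{j\geq m}\epsilon_j\|\varphi\| ,
\]
and the last term is at most $\|\varphi\|/2$ by \eqref{eq:m3}.

Put $S_e=A_e$ for the $\sF$ family and $S_e=A_e\cup B_e$ for the $\sG$ family. Since $|A_e|\leq|B_e|$, in both cases $S_e$ is a union of at most two final cones of size at most $j$. So $|S_e|\leq2j$, and by Lemma \ref{lem:count} each site lies in $S_e$ for at most $N(j)$ indices $e\in\mathcal E$.

\emph{Step 2: almost orthogonality.} We need two facts about each $\sK_e$. The first is that
\begin{equation}\label{eq:absorb}
\sK_e\sP_D=\sK_e\qquad\text{if $D$ lies in a part of $\mathcal P_{e-1}$ and $D\cap S_e=\emptyset$.}
\end{equation}
Such a $D$ is either contained in $Y_e$ or disjoint from $A_e\cup Y_e$. In both cases $\sP_D$ commutes with $\sP_{A_e\cup Y_e}$. For the $\sG$ family it also commutes with $\sP_{A_e\cup B_e}$. It is then absorbed by $\Delta_e$, which proves \eqref{eq:absorb}.

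For the second fact, let $h(X,S)=\rho^{|X\setminus S|}$ if $X$ meets $S$, and $h(X,S)=0$ otherwise. We claim that
\begin{equation}\label{eq:kill}
\|\sK_e\sP_{Z_e\setminus S}\|\leq2\big(h(X_e,S)+h(Y_e,S)\big)\qquad\text{if }S\cap S_e=\emptyset .
\end{equation}
Put $D=Z_e\setminus S$, so that $A_e\subseteq S_e\subseteq D$. Let $Y'$ be either $Y_e$ or $A_e\cup Y_e$. Then
\[
\|\sP_{Y'}\sP_D-\sP_{Y_e\cup D}\|\leq h(Y_e,S),\qquad\|\sP_{X_e}\sP_{Y_e\cup D}-\sP_{Z_e}\|\leq h(X_e,S).
\]
Each bound follows from (P3) if the side in question meets $S$, and from (P1) if it does not. Together they give
\[
\|\sR_e(\sP_{X_e}\sP_{Y'}\sP_D-\sP_{Z_e})\|\leq h(X_e,S)+h(Y_e,S).
\]
For $Y'=A_e\cup Y_e$, the operator on the left is $\sF_e\sP_D$, which settles the $\sF$ family. For $Y'=Y_e$, it is $\Delta_e\sP_D$. For the $\sG$ family we have $A_e\cup B_e\subseteq D$, so $\sG_e\sP_D=\Delta_e\sP_D-\sF_e\sP_D$. This proves \eqref{eq:kill}.

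Now let $e<e'$ in $\mathcal E$ with $S_e\cap S_{e'}=\emptyset$. The set $D=Z_e\setminus S_{e'}$ lies in a part of $\mathcal P_{e'-1}$, so \eqref{eq:absorb} gives $\sK_{e'}^*=\sP_D\sK_{e'}^*$. By \eqref{eq:kill},
\begin{equation}\label{eq:cross}
\|\sK_{e'}\sK_e^*\|=\|\sK_e\sK_{e'}^*\|\leq2\rho^j\big(h(X_e,S_{e'})+h(Y_e,S_{e'})\big).
\end{equation}

\emph{Step 3: summation.} The squared norm of the map $\varphi\mapsto(\sK_e\varphi)_{e\in\mathcal E}$ is the norm of the block matrix $(\sK_e\sK_{e'}^*)_{e,e'}$. This is at most the norm of the symmetric scalar matrix $(\|\sK_e\sK_{e'}^*\|)_{e,e'}$, and hence at most its largest row sum. Put
\[
\Lambda=\sum_{k\geq1}\rho^{(k-2j)_+}\leq\frac{2j}{1-\rho}.
\]
The terms of this series are nonincreasing, so $k\rho^{(k-2j)_+}\leq\Lambda$ for every $k$. Also $h(X,S)\leq\rho^{(|X|-2j)_+}$ if $|S|\leq2j$. Fix $e$ and split its row into three parts.
\begin{itemize}
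\item At most $2jN(j)$ indices $e'$, including $e$, have $S_{e'}\cap S_e\neq\emptyset$. They contribute at most $2jN(j)\rho^{2j}$.
\item Consider the remaining $e'>e$. Each side $X$ of $e$ meets at most $|X|N(j)$ of the sets $S_{e'}$. By \eqref{eq:cross}, these indices contribute at most $4N(j)\Lambda\rho^j$.
\item Consider the remaining $e'<e$. Only sides of $e'$ that contain one of the at most $2j$ sites of $S_e$ matter, and the sides containing a given site have distinct sizes. By \eqref{eq:cross} with $e$ and $e'$ exchanged, these indices contribute at most $4j\Lambda\rho^j$.
\end{itemize}
The row sum is therefore at most $18j^2N(j)\rho^j/(1-\rho)$, which is at most $\epsilon_j^2$ by \eqref{eq:m1}. This proves \eqref{eq:bessel}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
If $n<m$, Lemma \ref{lem:width} gives a gap of at least $\eta_M$. Otherwise, replace the circuit by the one from Lemma \ref{lem:coarse}, which has the same product and local gap $\eta_M$. Take $f_0$ with $\sP_Vf_0=0$, and define $f_s$ and $\lambda_s$ for the new circuit as in Proposition \ref{prop:charge}. Then $\sP_Vf_L=0$. By Propositions \ref{prop:static} and \ref{prop:charge}, and by summing \eqref{eq:pyth} over $s$,
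\[
\|f_L\|^2\leq4C_*\sum_{s=1}^L\lambda_s^2\leq\frac{4C_*}{\eta_M}\big(\|f_0\|^2-\|f_L\|^2\big).
\]
Thus $\|f_L\|^2\leq\frac{4C_*}{4C_*+\eta_M}\|f_0\|^2$. The product of the gates fixes the range of $\sP_V$, and $C_*$ and $\eta_M$ depend only on $\rho$ and $\eta$, so the theorem follows.
\end{proof}

\section{Optimality of Results}\label{sec:opt}

We finish by showing that our gap bounds are tight up to constants and that their hypotheses cannot be dropped. Three questions are not answered here. The first is whether the brickwork is exactly the worst connected architecture. The second is whether the constant is independent of $t$ when $q$ is not a power of two; Corollary \ref{cor:main} reduces this to the brickwork. The third is whether $O(\log n)$ connected blocks always suffice for a design when $t$ is fixed, as suggested for graphs in \cite{BAC2}. The conversion in Lemma \ref{lem:design} is too lossy to show this.

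For the examples, identify the space on which the $\sP_A$ act with the operators on $t$ copies of the system, so that $\sP_A$ averages conjugation by $U^{\otimes t}$. For $t\geq2$ and $S\subseteq V$, let $\omega_S$ be the operator that exchanges the first two copies on the sites of $S$. It is fixed by $\sP_g$ whenever $g$ is contained in $S$ or disjoint from it. Put $\varphi_S=(\sI-\sP_V)\omega_S$. The $\omega_S$ are linearly independent, and $\sP_V\omega_S$ lies in the span of $\omega_\emptyset$ and $\omega_V$ by Schur--Weyl duality. So the $\varphi_S$ with $\emptyset\neq S\subsetneq V$ are linearly independent.

\medskip\noindent\textbf{Necessity of Connectivity.}
If no gate crosses the cut $(S,V\setminus S)$, then the moment operator fixes $\varphi_S$. Thus for $t\geq2$, the gap of an architecture on qubits is zero if it is disconnected and at least $c$ otherwise.

\medskip\noindent\textbf{The Upper Bound in Theorem \ref{thm:graph}.}
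Let $S$ attain the minimum in $\kappa(p)$. Only pairs that cross this cut move $\varphi_S$, so
\[
\langle\varphi_S,(\sI-\sQ_p)\varphi_S\rangle=\sum_gp(g)\|(\sI-\sP_g)\varphi_S\|^2\leq\kappa(p)\|\varphi_S\|^2 .
\]
Since $\varphi_S\neq0$ and $\sP_V\varphi_S=0$, this completes the proof of Theorem \ref{thm:graph}.

\medskip\noindent\textbf{Optimality of the Rate per Block.}
The proof of Theorem \ref{thm:design} bounds the distance of the moment operator from $\sP_V$ by $e^{-ck}$ after $k$ connected blocks. No faster order of decay holds for all architectures. Let $n\geq3$ and $t\geq 2$, and write $\varphi_i=\varphi_{\{1,\ldots,i\}}$, so that $\varphi_0=\varphi_n=0$. For qubits, the standard second-moment formula gives $\sP_{\{i,i+1\}}\varphi_i=\frac25(\varphi_{i-1}+\varphi_{i+1})$, and this gate fixes the other $\varphi_{i'}$. The brickwork operator $\sQ$ therefore acts on the span of $\varphi_1,\ldots,\varphi_{n-1}$ by a nonnegative matrix whose first diagonal entry is $4/25$. Its spectral radius is at least that entry, so $\|\sQ^k-\sP_V\|\geq(4/25)^k$.

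\medskip\noindent\textbf{Necessity of Gluing.}
Theorem \ref{thm:abstract} fails without (P3). On $\mathbb R^n$, let $\sP_A$ replace the coordinates in $A$ by their average. Then (P1) and (P2) hold. For the path $\{1,2\},\ldots,\{n-1,n\}$ in any order, Lemma \ref{lem:gao} applied to $f(i)=i-\frac{n+1}2$ shows that the gap is at most $24/(n(n+1))$. In fact, (P3) is exactly the right hypothesis. The proof of Lemma \ref{lem:glue} derives it from (P1), (P2), and a gap for brickworks on all ordered subsets of $V$. So under (P1) and (P2), the following are equivalent, with constants independent of $n$: a uniform gap for these brickworks, exponential gluing, and a uniform gap for all connected architectures on all subsets of $V$.

\end{document}
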